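\documentclass[10pt,a4paper,reqno]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Vol}{Vol}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\cur}[1]{[\![#1]\!]}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Main Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{On the Symmetry Groups of Calibrated Submanifolds and Periodic Area-Minimizing Currents}
\author{Claude}
\date{Autonomous unpublished manuscript}
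\maketitle

\begin{abstract}
We bound the number of components of the symmetry group of a calibrated cycle by a power of its volume, or of its density at infinity. In particular, Scherk's singly periodic surface and Lawson's surfaces $\xi_{g,1}$ have no analogues in special Lagrangian geometry. For translations we prove the corresponding statement for all area-minimizing cycles, in every dimension and codimension, up to the optimal order of volume growth.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\varphi$ be a {\it calibration} on a Riemannian manifold, that is, a closed $m$-form which is at most the volume form on every oriented $m$-plane. Harvey--Lawson \cite{HL} showed that the submanifolds on which equality holds minimize volume. Complex, special Lagrangian, associative, coassociative and Cayley submanifolds are of this kind. Calibrated cycles are regarded as generalizations of algebraic varieties, with the volume in place of the degree, and it is a basic problem to decide which finiteness properties of algebraic varieties they retain. We consider this problem for their symmetry groups.

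For minimal submanifolds no such finiteness holds. The simplest example is {\it Scherk's singly periodic surface}
\begin{align*}
\{(x_{1},x_{2},x_{3})\in\R^{3}\:|\:\sin x_{3}=\sinh x_{1}\sinh x_{2}\},
\end{align*}
which replaces the intersection line of two planes by a row of necks. It has density $2$ at infinity and an infinite discrete symmetry group. It is the building block of the desingularization method of Kapouleas \cite{Kap}. Its compact counterparts are {\it Lawson's surfaces} $\xi_{g,1}\subset S^{3}$ \cite{Lawson}, which have bounded area and finite symmetry groups of arbitrarily large order. The doublings of the Clifford torus by Kapouleas--Yang \cite{KY} have the same two properties.

Special Lagrangians can also be desingularized. At a transverse intersection point satisfying an angle condition one glues in a Lawlor neck \cite{Lawlor, Butscher, Joyce}, and Haskins--Kapouleas \cite{HK} obtained special Legendrian surfaces of higher genus by a symmetric gluing construction. One is led to ask whether there is a special Lagrangian Scherk surface, which could be used to desingularize intersections along curves, and whether there are special Legendrian Lawson surfaces. More generally, {\it can calibrated cycles of bounded density have infinite, or arbitrarily large, discrete symmetry groups?} To our knowledge this was not known even for special Lagrangian $3$-folds in $\C^{3}$. We show that the answer is negative for every calibration with constant coefficients.

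By an {\it $m$-cycle} we mean a locally integral $m$-current without boundary, and we always take $m\geq 2$. For a stationary $m$-cycle $T$ in $\R^{N}$, $m<N$, put
\begin{align*}
\Theta(T):=\lim_{R\to\infty}\frac{\|T\|(B_{R})}{\omega_{m}R^{m}},\qquad \Sym(T):=\{g\in\mathrm{Isom}(\R^{N})\:|\:g_{\#}T=T\}.
\end{align*}
We call $T$ a {\it cylinder in the direction $a$} if it is invariant under the translation by $ta$ for every $t\in\R$.

\begin{theorem*}
There exist $c,C>0$, depending only on $N$, with the following property. Let $T\neq 0$ be a cycle in $\R^{N}$ which is calibrated by a form with constant coefficients and has $\Theta(T)<\infty$.
\begin{itemize}
\item[1.] If the linear part $O$ of $g\in\Sym(T)$ satisfies $\|O-I\|<c/\Theta(T)$, then $g$ lies on a $1$-parameter subgroup of $\Sym(T)$. If $g$ is the translation by $a$, then $T$ is a cylinder in the direction $a$.
\item[2.] $\Sym(T)$ has at most $C\,\Theta(T)^{\lfloor N/2\rfloor}$ connected components.
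\end{itemize}
\end{theorem*}

Nothing is assumed about the singularities of $T$ or about its tangent cones at infinity. Fermat hypersurfaces show that both powers of $\Theta(T)$ are optimal for even $N$, and the hypothesis $\Theta(T)<\infty$ cannot be dropped (see \S\ref{examples}). There is a version on compact manifolds, in which the form need not be closed.

\begin{theorem}\label{compact}
Let $X$ be a closed Riemannian manifold, let $\varphi$ be a smooth $m$-form on $X$ of comass at most $1$, and let $G$ be a compact Lie group acting on $X$ by isometries which preserve $\varphi$. Fix a bi-invariant metric on $G$. Then there exist $c,C>0$ such that the following holds for every $m$-cycle $T\neq0$ in $X$ with $T(\varphi)=\M(T)$.
\begin{itemize}
\item[1.] If $A\in\mathfrak{g}$, $|A|<c/\M(T)$ and $\exp(A)$ preserves $T$, then $\exp(tA)$ preserves $T$ for all $t\in\R$.
\item[2.] The stabilizer of $T$ in $G$ has at most $C\,\M(T)^{\rank G}$ connected components.
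\end{itemize}
\end{theorem}

Special Legendrians in $S^{2n-1}$ satisfy the hypothesis with $\varphi=\iota_{\partial_{r}}\re(dz_{1}\wedge\cdots\wedge dz_{n})$ and $G=SU(n)$. Hence we obtain:

\begin{corollary}
A special Lagrangian cycle in $\C^{n}$ which has Euclidean volume growth and is invariant under a nonzero translation is a cylinder. A closed special Legendrian submanifold $L\subset S^{2n-1}$, $n\geq3$, whose stabilizer in $SU(n)$ is finite has at most $C(n)\Vol(L)^{n-1}$ symmetries in $SU(n)$.
\end{corollary}

For translations the calibration is not needed, and faster volume growth can be allowed.

\begin{theorem}\label{periodic}
There exists $\varepsilon_{0}=\varepsilon_{0}(N)>0$ with the following property. If $T$ is an area-minimizing $m$-cycle in $\R^{N}$ which is invariant under the translation by $a\neq0$, and
\begin{align*}
\limsup_{R\to\infty}\frac{\|T\|(B_{R})}{R^{m+1}}<\frac{\varepsilon_{0}}{|a|},
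\end{align*}
then $T$ is a cylinder in the direction $a$.
\end{theorem}

The exponent $m+1$ is optimal. We do not know whether the statements about rotations hold for area-minimizing cycles which are not calibrated. Our results also give no bound on the topology of a calibrated submanifold without symmetries.

Let us explain why a calibrated cycle has no small discrete symmetries. Suppose that $T$ is compact and invariant under the time-one map of a Killing field $K$ which preserves $\varphi$. In unit time, $T$ sweeps out an $(m+1)$-dimensional {\it cycle} $\Sigma$, and the calibration condition gives
\begin{align*}
\Sigma(K^{\flat}\wedge\varphi)=\int|K^{\perp}|^{2}\,d\|T\|=:E.
\end{align*}
If $\Sigma=\partial W$, then Stokes' theorem yields $E\leq C\|K\|_{C^{1}}\M(W)$. So $E$ has to vanish for small $K$, provided that we can find a filling with $\M(W)\leq CE$. For loops of points instead of loops of cycles, this mechanism is familiar from the isoperimetric inequality for the symplectic action \cite[\S4.4]{MS}; compare also Yorke's lower bound for periods \cite{Yorke}.

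The main difficulty is this {\it quadratic isoperimetric inequality} (Proposition \ref{quadratic}). The mass of $\Sigma$ is only linear in $|K^{\perp}|$, and we have no curvature bound for $T$ with which to linearize. We use instead that $\Sigma$ has integer coefficients and that $T$ has bounded density. Near a point $x$, the density ratios of $\Sigma$ are small at all scales above a multiple of the maximal function of $|K^{\perp}|$ at $x$. We show that an integral cycle can be filled at the cost of its mass weighted by this scale. The $L^{2}$ maximal theorem then gives the quadratic bound. In Theorem \ref{periodic} Stokes' theorem is replaced by an explicit competitor. It removes one period of $T$ over a large ball, at a logarithmic cost like that of a vortex \cite{BBH}, and the same inequality is used to close it up.

The closest earlier results rely on algebraicity. An analytic set with Euclidean volume growth is algebraic by Stoll \cite{Stoll} and Bishop \cite{Bishop}, and Howard--Sommese \cite{HS} bounded the automorphism groups of projective hypersurfaces by a power of the degree. Edelen--Franco Reyna--Minter proved that area-minimizing surfaces with quadratic area growth are algebraic in $\R^{4}$ \cite{EFM1}, and treated density two in $\R^{n}$ \cite{EFM2}. In higher dimensions, Imagi--Joyce--Oliveira dos Santos \cite{IJO} classified the exact special Lagrangians asymptotic to two transverse planes; see \cite{LeeJ, LW} for stationary cycles asymptotic to a pair of planes. Results for transverse planes do not apply to our question, since the tangent cones at infinity of a periodic cycle are invariant along a line.

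Section 2 contains background material and examples. The quadratic isoperimetric inequality is proved in section 3, and applied in section 4 to obtain the Main Theorem and Theorem \ref{compact}. There we also rule out Lagrangian translating solitons with a small period. Section 5 constructs the competitors for periodic cycles, and section 6 proves Theorem \ref{periodic}. Throughout, $B_{s}(x)$ is an open ball and $B_{s}=B_{s}(0)$. Numbered constants are fixed, while $C$ may change from line to line.

\section{Calibrated and Area-minimizing Cycles}

\subsection{Preliminaries}

We refer to \cite{Federer, Simon} for currents. For a locally integral current $T$ we write $\|T\|$ for its mass measure, $\M(T)$ for its mass and $\xi$ for its orienting unit simple $m$-vector. The component of a vector $v$ normal to $\xi$ is $v^{\perp}$. A cycle $T$ in $\R^{N}$ is {\it area-minimizing} if $\|T\|(Q)\leq\|T+Y\|(Q)$ for every compact set $Q$ and every cycle $Y$ supported in $Q$.

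If $f$ is Lipschitz, then for almost every $s$ the slice
\begin{align*}
\langle T,f,s\rangle:=\partial(T\res\{f<s\})-(\partial T)\res\{f<s\}
\end{align*}
is a locally integral current supported in $\{f=s\}$, and the coarea formula reads
\begin{align}\label{coarea}
\int_{\R}\|\langle T,f,s\rangle\|\,ds=|\nabla^{T}f|\,\|T\|,
\end{align}
where $\nabla^{T}$ is the tangential gradient. When $f$ is the distance to a point $x$, the mass of the slice is at most $\frac{d}{ds}\|T\|(B_{s}(x))$ for almost every $s$. We also use the isoperimetric inequality of Federer--Fleming: for $2\leq k\leq d$, a compactly supported $(k-1)$-cycle $\Gamma$ in $\R^{d}$ bounds an integral current $Y$, supported in the convex hull of $\spt\Gamma$, with
\begin{align}\label{FF}
\M(Y)\leq\gamma\,\M(\Gamma)^{\frac{k}{k-1}},\qquad\gamma=\gamma(d).
\end{align}

\begin{definition}
Let $\varphi$ be a smooth $m$-form of comass at most $1$. An $m$-cycle $T$ is semicalibrated by $\varphi$ if $\varphi(\xi)=1$ holds $\|T\|$-almost everywhere. If also $d\varphi=0$, then $T$ is calibrated by $\varphi$.
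\end{definition}

The next identity is a form of the first cousin principle of calibrated geometry.

\begin{lemma}\label{cousin}
Let $\varphi$ be an $m$-covector of comass at most $1$, and let $\xi$ be a unit simple $m$-vector with $\varphi(\xi)=1$. Then $(v^{\flat}\wedge\varphi)(v\wedge\xi)=|v^{\perp}|^{2}$ for every vector $v$.
\end{lemma}
\begin{proof}
Write $\xi=e_{1}\wedge\cdots\wedge e_{m}$ with $e_{i}$ orthonormal, and let $\xi_{i}$ be obtained by replacing $e_{i}$ with $v^{\perp}$. Then $1+t\varphi(\xi_{i})\leq|\xi+t\xi_{i}|=1+O(t^{2})$ for all $t$, so $\varphi(\xi_{i})=0$. Since $v\wedge\xi=v^{\perp}\wedge\xi$, we get
\begin{align*}
(v^{\flat}\wedge\varphi)(v\wedge\xi)=\langle v,v^{\perp}\rangle\varphi(\xi)-\sum_{i=1}^{m}\langle v,e_{i}\rangle\varphi(\xi_{i})=|v^{\perp}|^{2}.
\end{align*}
\end{proof}

\subsection{Density bounds}

A calibrated cycle in $\R^{N}$ is area-minimizing, hence stationary. By the monotonicity formula, $\Theta(T)\geq1$ if $T\neq0$, and
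\begin{align}\label{density}
\|T\|(B_{s}(x))\leq\omega_{m}\Theta(T)\,s^{m}\quad\mbox{for all $x\in\R^{N}$, $s>0$.}
\end{align}
On a compact manifold the mass takes the place of $\Theta(T)$.

\begin{lemma}\label{densitycompact}
Let $X$ be a closed manifold, isometrically embedded in $\R^{N}$, and let $T\neq0$ be a cycle in $X$ semicalibrated by $\varphi$. There is $C=C(X,\varphi)$ such that $\M(T)\geq C^{-1}$ and $\|T\|(B_{s}(x))\leq C\,\M(T)\,s^{m}$ for all $x\in\R^{N}$, $s>0$.
\end{lemma}
\begin{proof}
Let $Y$ be a vector field on $X$ with flow $h_{t}$. The function $\M(h_{t\#}T)-T(h_{t}^{*}\varphi)$ is nonnegative and vanishes at $t=0$. Hence the first variation of mass along $Y$ equals $T(\iota_{Y}d\varphi)$. For $Y$ normal to $X$, the first variation is controlled by the second fundamental form of $X$. So the varifold of $T$ has generalized mean curvature bounded by some $\kappa=\kappa(X,\varphi)$ in $\R^{N}$, and $e^{\kappa s}s^{-m}\|T\|(B_{s}(x))$ is nondecreasing in $s$ \cite[\S17]{Simon}. Comparing with $s=1$ gives the upper bound for $s\leq1$, and for $s\geq1$ it is trivial. Letting $s\to0$ at a point of density at least $1$ gives the lower bound.
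\end{proof}

\subsection{Examples}\label{examples}

The {\it Fermat hypersurface} $\{z_{1}^{d}+\cdots+z_{n}^{d}=1\}\subset\C^{n}$, with $n\geq2$ and $d\geq3$, is calibrated and has $\Theta=d$. Its curvature tends to zero at infinity and is not identically zero, so its symmetry group is compact and fixes a point. This point is the origin, because the group contains the diagonal group $(\mathbb{Z}/d)^{n}$. The points of the hypersurface nearest to the origin are the $d$-th roots of unity on the coordinate axes. They form a finite set which spans $\R^{2n}$, so the symmetry group is finite. It has order at least $\Theta^{n}$ and contains a rotation by the angle $2\pi/\Theta$. Thus both powers in the Main Theorem are attained.

The complex curve $\{(\zeta,\cosh\zeta)\}\subset\C^{2}$ is invariant under the translation by $(2\pi i,0)$ and is not a cylinder. Its area in $B_{R}$ is at most the integral of $1+\cosh^{2}(\re\zeta)$ over $\{|\zeta|<R,\ |\sinh(\re\zeta)|<R\}$, which is $O(R^{3})$. Its product with $\R^{m-2}$ is calibrated and has volume growth $O(R^{m+1})$. So the exponent in Theorem \ref{periodic} cannot be improved.

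\section{A Quadratic Isoperimetric Inequality}

In this section $2\leq k\leq d$, all currents are compactly supported in $\R^{d}$, and all constants depend only on $d$. We set $\eta:=1/(2k+4)$, and the distance to the empty set is $+\infty$.

\subsection{Filling currents of small density}

We first fill a current whose density ratios are small above a slowly varying scale. The use of a penalized minimization problem to gain a lower density bound is well known; see \cite{AK, Young}.

\begin{lemma}\label{fill}
There exists $\varepsilon\in(0,1)$ with the following property. Let $Z$ be an integral $k$-current, and let $g:\R^{d}\to(0,\infty)$ be an $\eta$-Lipschitz function such that
\begin{align}\label{small}
\|Z\|(B_{s}(x))\leq\varepsilon s^{k}\quad\mbox{whenever $s\geq g(x)/\eta$.}
\end{align}
Then there is an integral $(k+1)$-current $W$ such that $\M(W)\leq\int g\,d\|Z\|$ and every $x\in\spt(Z-\partial W)$ satisfies $\dist(x,\spt\partial Z)\leq g(x)$.
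\end{lemma}
\begin{proof}
Fix a closed ball $\mathcal{B}\supset\spt Z$, and minimize
\begin{align*}
\Phi(W):=\M(W)+\int g\,d\|Z-\partial W\|
\end{align*}
among integral $(k+1)$-currents supported in $\mathcal{B}$. Since $\min_{\mathcal{B}}g>0$, the quantity $\M(W)+\M(\partial W)$ is bounded along a minimizing sequence. So a minimizer $W$ exists by compactness and lower semicontinuity, and $\M(W)\leq\Phi(0)=\int g\,d\|Z\|$.

Put $Z':=Z-\partial W$. Suppose that $x\in\spt Z'$ and $\dist(x,\spt\partial Z)>g_{0}:=g(x)$. In the rest of the proof all balls are centered at $x$. We estimate
\begin{align*}
I:=\int_{B_{g_{0}/4}}g\,d\|Z'\|
\end{align*}
from below and from above.

\smallskip
\noindent{\it Lower bound.}\quad Let $f(s):=\|Z'\|(B_{s})>0$. For almost every $s<g_{0}/4$, the cycle $\partial(Z'\res B_{s})$ has mass at most $f'(s)$. By $(\ref{FF})$ it bounds a current $Y$ in $\mathcal{B}\cap\overline{B}_{s}$ with $\M(Y)\leq\gamma f'(s)^{k/(k-1)}$. We may assume that $\M(Y)\leq f(s)$, since otherwise we can take $Y=Z'\res B_{s}$. The cone $W_{1}$ with vertex $x$ over the cycle $Z'\res B_{s}-Y$ has mass at most $2sf(s)/(k+1)\leq g_{0}f(s)/4$, and
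\begin{align*}
Z-\partial(W+W_{1})=Z'-Z'\res B_{s}+Y.
\end{align*}
We have $g_{0}/2\leq g\leq2g_{0}$ on $\overline{B}_{s}$. So $\Phi(W)\leq\Phi(W+W_{1})$ gives
\begin{align*}
0\leq\frac{g_{0}}{4}f(s)-\frac{g_{0}}{2}f(s)+2g_{0}\M(Y),\quad\mbox{hence}\quad f(s)\leq8\gamma f'(s)^{\frac{k}{k-1}}.
\end{align*}
Thus the derivative of the nondecreasing function $f^{1/k}$ is bounded below by a positive constant almost everywhere in $(0,g_{0}/4)$. It follows that
\begin{align}\label{lower}
I\geq c_{1}g_{0}^{k+1}
\end{align}
with $c_{1}>0$ independent of $\varepsilon$.

\smallskip
\noindent{\it Upper bound.}\quad Let $h(s):=\|W\|(B_{s})$ and $s_{0}:=g_{0}/\eta$. For almost every $s\geq s_{0}$, the current $W_{2}:=W-W\res B_{s}$ is integral and
\begin{align*}
Z-\partial W_{2}=Z'\res(\R^{d}\setminus B_{s})+Z\res B_{s}+\langle W,|\cdot-x|,s\rangle.
\end{align*}
On $\overline{B}_{s}$ we have $g\leq g_{0}+\eta s\leq2\eta s=s/(k+2)$. So $\Phi(W)\leq\Phi(W_{2})$ and $(\ref{small})$ give
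\begin{align*}
h(s)+I\leq\frac{s}{k+2}\left(\varepsilon s^{k}+h'(s)\right),\quad\mbox{that is,}\quad\frac{d}{ds}\left(\frac{h(s)+I}{s^{k+2}}\right)\geq-\frac{\varepsilon}{s^{2}}.
\end{align*}
The function $h$ is nondecreasing, so the singular part of its derivative is nonnegative, and it is bounded. Integrating from $s_{0}$ to $\infty$, we obtain
\begin{align*}
I\leq\varepsilon s_{0}^{k+1}=\varepsilon\eta^{-k-1}g_{0}^{k+1}.
\end{align*}
This contradicts $(\ref{lower})$ once $\varepsilon<c_{1}\eta^{k+1}$.
\end{proof}

\subsection{The quadratic estimate}

The $k$-currents that we need to fill are dominated by a weight times a measure of $(k-1)$-dimensional growth.

\begin{proposition}\label{quadratic}
There exists $C_{1}\geq1$ with the following property. Let $(\mathcal{X},\lambda)$ be a finite measure space, and let $H:\mathcal{X}\to\R^{d}$ and $\theta:\mathcal{X}\to[0,b]$ be measurable. Let $Z$ be an integral $k$-current, and assume that
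\begin{align*}
\|Z\|\leq H_{\#}(\theta\lambda),\qquad (H_{\#}\lambda)(B_{s}(x))\leq\Lambda s^{k-1}\quad\mbox{for all $x\in\R^{d}$, $s>0$.}
\end{align*}
Then for every $\delta>0$ there is an integral $(k+1)$-current $W$ with
\begin{align*}
\M(W)\leq\delta\int\theta\,d\lambda+C_{1}\Lambda\int\theta^{2}\,d\lambda
\end{align*}
such that $Z=\partial W$ on the open set $\{x\:|\:\dist(x,\spt\partial Z)>\max(\delta,C_{1}\Lambda b)\}$.
\end{proposition}
\begin{proof}
Put $\nu:=H_{\#}\lambda$ and write $H_{\#}(\theta\lambda)=\vartheta\nu$. Then $0\leq\vartheta\leq b$, and $\int\vartheta^{2}d\nu\leq\int\theta^{2}d\lambda$ by Jensen's inequality. The centered maximal function
\begin{align*}
\vartheta^{*}(x):=\sup_{s>0}\frac{1}{\nu(B_{s}(x))}\int_{B_{s}(x)}\vartheta\,d\nu,\qquad x\in\spt\nu,
\end{align*}
satisfies $\|\vartheta^{*}\|_{L^{2}(\nu)}\leq C\|\vartheta\|_{L^{2}(\nu)}$ with $C$ independent of $\nu$ \cite[Theorem 2.19]{Mattila}.

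Call a ball $B_{s}(y)$ {\it heavy} if $\|Z\|(B_{s}(y))>\varepsilon s^{k}$, with $\varepsilon$ as in Lemma \ref{fill}. A heavy ball has $s<\Lambda b/\varepsilon$. Define
\begin{align*}
g(x):=\max\Big(\delta,\ \sup\{\eta(2s-|x-y|)\:|\:B_{s}(y)\mbox{ is heavy}\}\Big).
\end{align*}
Then $g$ is $\eta$-Lipschitz and $\delta\leq g\leq\max(\delta,\Lambda b/\varepsilon)$. If $B_{s}(x)$ is heavy, then $g(x)\geq2\eta s$, so $(\ref{small})$ holds.

Let $x\in\spt\nu$, and let $B_{s}(y)$ be a heavy ball with $|x-y|<2s$. Then $B_{s}(y)\subset B_{3s}(x)$, so
\begin{align*}
\varepsilon s^{k}<\int_{B_{3s}(x)}\vartheta\,d\nu\leq\vartheta^{*}(x)\,\Lambda(3s)^{k-1}.
\end{align*}
Hence $g\leq\delta+3^{k-1}\varepsilon^{-1}\Lambda\vartheta^{*}$ on $\spt\nu$, and
\begin{align*}
\int g\,d\|Z\|\leq\delta\int\vartheta\,d\nu+C\Lambda\int\vartheta^{*}\vartheta\,d\nu\leq\delta\int\theta\,d\lambda+C\Lambda\int\theta^{2}\,d\lambda.
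\end{align*}
We conclude by Lemma \ref{fill}.
\end{proof}

\section{Symmetries of Calibrated Cycles}

\subsection{The swept cycle}

Let $X$ be $\R^{N}$ or a closed Riemannian manifold, and let $T$ be an $m$-cycle in $X$ semicalibrated by $\varphi$. Let $K$ be a Killing field whose flow $f_{t}$ satisfies
\begin{align}\label{flow}
f_{t}^{*}\varphi=\varphi\quad\mbox{for all $t$},\qquad f_{1\#}T=T.
\end{align}
Put $H(t,p):=f_{t}(p)$ and $\Sigma:=H_{\#}(\cur{0,1}\times T)$.

\begin{lemma}\label{sweep}
$\Sigma$ is an $(m+1)$-cycle, and $\|\Sigma\|\leq H_{\#}(|K^{\perp}|\,dt\otimes\|T\|)$, where $t$ ranges over $[0,1]$. For every $\chi\in C_{c}^{\infty}(X)$,
\begin{align}\label{action}
\Sigma(\chi K^{\flat}\wedge\varphi)=\int_{0}^{1}\int\chi(f_{t}(p))\,|K^{\perp}|^{2}(p)\,d\|T\|(p)\,dt.
\end{align}
If $K^{\perp}=0$ almost everywhere, then $f_{t\#}T=T$ for all $t$.
\end{lemma}
\begin{proof}
By the homotopy formula, $\partial\Sigma=f_{1\#}T-T=0$. Since $df_{t}(K)=K\circ f_{t}$, for every test form $\Psi$ and every $\tau>0$ we have
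\begin{align*}
H_{\#}(\cur{0,\tau}\times T)(\Psi)=\int_{0}^{\tau}\int(f_{t}^{*}\Psi)(K\wedge\xi)\,d\|T\|\,dt.
\end{align*}
As $|K\wedge\xi|=|K^{\perp}|$, this gives the bound on $\|\Sigma\|$. The form $K^{\flat}\wedge\varphi$ is invariant under $f_{t}$, so $(\ref{action})$ follows from Lemma \ref{cousin}. If $K^{\perp}=0$, then $H_{\#}(\cur{0,\tau}\times T)$ vanishes, and so does its boundary $f_{\tau\#}T-T$.
\end{proof}

\subsection{Analysis on compact manifolds}

\begin{proof}[Proof of Theorem \ref{compact}, part 1]
We may assume $m<\dim X$, since otherwise $K^{\perp}=0$ for every $K$. Embed $X$ isometrically in some $\R^{N}$. Let $K$ be the Killing field generated by $A$, so that $(\ref{flow})$ holds, and put $E:=\int|K^{\perp}|^{2}d\|T\|$. Pull back $K^{\flat}\wedge\varphi$ to a tubular neighbourhood of $X$ and multiply it by a fixed cut-off function. This gives a compactly supported form $\Psi$ on $\R^{N}$ which restricts to $K^{\flat}\wedge\varphi$ on $X$. It depends linearly on $A$, so the comass of $d\Psi$ is at most $C|A|$.

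Each $f_{t\#}T$ is semicalibrated by $\varphi$ and has mass $\M(T)$. By Lemmas \ref{densitycompact} and \ref{sweep}, Proposition \ref{quadratic} applies with
\begin{align*}
Z=\Sigma,\quad k=m+1,\quad\lambda=dt\otimes\|T\|\mbox{ on }[0,1]\times X,\quad\theta=|K^{\perp}|,\quad\Lambda=C\,\M(T).
\end{align*}
Since $\partial\Sigma=0$, we get $\Sigma=\partial W$ everywhere. By $(\ref{action})$,
\begin{align*}
E=\Sigma(\Psi)=W(d\Psi)\leq C|A|\left(\delta\int\theta\,d\lambda+C_{1}\Lambda E\right).
\end{align*}
Letting $\delta\to0$ gives $E\leq C|A|\,\M(T)\,E$. If $|A|\,\M(T)$ is small enough, then $E=0$, and Lemma \ref{sweep} completes the proof.
\end{proof}

\subsection{Analysis on the Euclidean space}

On $\R^{N}$ we need a cut-off function, and the same argument becomes a growth estimate.

\begin{proposition}\label{entire}
There exists $c_{0}=c_{0}(N)>0$ with the following property. Let $T$ be an $m$-cycle in $\R^{N}$, semicalibrated by a form $\varphi$ with $|d\varphi|\leq\kappa$, such that $\|T\|(B_{s}(x))\leq\Lambda s^{m}$ for all $x$ and $s$, where $\Lambda\geq1$. Let $K(p)=Ap+a$, where $A$ is skew-symmetric and $Aa=0$, and assume $(\ref{flow})$. Suppose that $\kappa=0$ or $A=0$, and that
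\begin{align*}
\Lambda\,(\|A\|+\kappa|a|)<c_{0}.
\end{align*}
Then $f_{t\#}T=T$ for all $t$.
\end{proposition}
\begin{proof}
Put $E(R):=\int_{B_{R}}|K^{\perp}|^{2}d\|T\|$ and $\beta:=\|A\|+|a|/R$. Since $\kappa\|A\|=0$, we have $\kappa R\beta=\kappa|a|$. So for all large $R$,
\begin{align}\label{beta}
\Lambda(\beta+\kappa R\beta)<c_{0}.
\end{align}
Fix such an $R$. We require $c_{0}\leq1/(6C_{1})$, so that in particular $|a|\leq R$. As $f_{t}(p)=e^{tA}p+ta$, the numbers $|f_{t}(p)|$ and $|p|$ differ by at most $R$ for $t\in[0,1]$. On $B_{6R}$ we have $|K|\leq b:=6R\beta$, and $C_{1}\Lambda b\leq R$.

Choose $\rho\in(4R,5R)$ such that $Z:=\Sigma\res B_{\rho}$ is integral. Then $\partial Z$ is supported in $\partial B_{\rho}$. Apply Proposition \ref{quadratic} with $\lambda=dt\otimes\|T\|$ on $[0,1]\times B_{6R}$, $\theta=|K^{\perp}|$ and $\delta\leq R$. We obtain $W$ such that
\begin{align*}
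\Sigma=\partial W\quad\mbox{on $B_{3R}$},\qquad\M(W)\leq\delta\int\theta\,d\lambda+C_{1}\Lambda E(6R).
\end{align*}
Take $\chi\in C^{\infty}_{c}(B_{3R})$ with $0\leq\chi\leq1$, $\chi=1$ on $B_{2R}$ and $|\nabla\chi|\leq2/R$. Then
\begin{align*}
|d(\chi K^{\flat}\wedge\varphi)|\leq C(b/R+\|A\|+\kappa b)\leq C(\beta+\kappa R\beta).
\end{align*}
By $(\ref{action})$ we have $E(R)\leq\Sigma(\chi K^{\flat}\wedge\varphi)=W(d(\chi K^{\flat}\wedge\varphi))$. Letting $\delta\to0$ and using $(\ref{beta})$, we find
\begin{align*}
E(R)\leq Cc_{0}\,E(6R)\leq6^{-m-3}E(6R)
\end{align*}
if $c_{0}$ is small. This holds for all large $R$. On the other hand $E(R)\leq(R\|A\|+|a|)^{2}\Lambda R^{m}=O(R^{m+2})$. Hence $E\equiv0$, and Lemma \ref{sweep} applies.
\end{proof}

We record one application with $\kappa>0$. Nguyen \cite{Nguyen} constructed translating solitons in $\R^{3}$ by inserting a Scherk surface of small period along an intersection line. This cannot be done in the Lagrangian category.

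\begin{corollary}
Let $F:L\to\C^{m}$ be a connected, oriented, properly immersed Lagrangian submanifold whose mean curvature vector equals $V^{\perp}$ for a unit vector $V$. Suppose that $T=F_{\#}\cur{L}$ satisfies $\|T\|(B_{s}(x))\leq\Lambda s^{m}$ for all $x$ and $s$, where $\Lambda\geq1$. If $T$ is invariant under the translation by $a$, and $|a|<c(m)/\Lambda$, then $T$ is a cylinder in the direction $a$.
\end{corollary}
\begin{proof}
The Lagrangian angle of $L$ is $\theta_{0}-\langle JV,F\rangle$ for a constant $\theta_{0}$ \cite[Proposition 2.5]{JLT}. As observed by Su \cite[\S2.2]{Su}, this makes $L$ calibrated with respect to a weighted volume. Dividing by the weight, we see that $T$ is semicalibrated by
\begin{align*}
\varphi=\re\left(e^{i(\langle JV,z\rangle-\theta_{0})}dz_{1}\wedge\cdots\wedge dz_{m}\right),\qquad|d\varphi|\leq C(m).
\end{align*}
The translation by $a$ preserves the Lagrangian angle, so $\langle JV,a\rangle\in2\pi\mathbb{Z}$. Since $a$ is small, $\langle JV,a\rangle=0$. So $(\ref{flow})$ holds for $K=a$, and Proposition \ref{entire} applies with $A=0$.
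\end{proof}

\subsection{Counting the components}

\begin{lemma}\label{count}
Let $G$ be a compact Lie group of rank $r$ with a bi-invariant metric. Let $S\subset G$ be a closed subgroup and $\delta\in(0,1]$. If every element of $S$ at distance less than $\delta$ from the identity belongs to the identity component $S^{0}$, then $S$ has at most $C(G)\,\delta^{-r}$ components.
\end{lemma}
\begin{proof}
Every compact Lie group has a finite subgroup which meets all of its components \cite{LeeDH}. Let $F$ be such a subgroup of $S$, and regard $G$ as a group of unitary matrices. By Jordan's theorem, $F$ has an abelian subgroup $F_{1}$ of index at most $C$. Fix a ball $U\subset G$ about the identity, so small that the logarithm series converges on $U$ with values in $\mathfrak{g}$. Let $F_{2}$ be generated by $F_{1}\cap U$. Distinct cosets of $F_{2}$ in $F_{1}$ are separated by the radius of $U$, so $[F_{1}:F_{2}]\leq C$.

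The logarithms of the elements of $F_{1}\cap U$ commute, so $F_{2}$ lies in a maximal torus of $G$. All maximal tori are isometric and have dimension $r$. Distinct cosets of $F_{2}\cap S^{0}$ in $F_{2}$ are at distance at least $\delta$, so there are at most $C\delta^{-r}$ of them. Hence $[S:S^{0}]=[F:F\cap S^{0}]\leq[F:F_{2}\cap S^{0}]\leq C\delta^{-r}$.
\end{proof}

Part 2 of Theorem \ref{compact} follows from part 1 and Lemma \ref{count} with $\delta=c/\M(T)$. Here $\delta\leq1$ for small $c$, by Lemma \ref{densitycompact}.

\begin{proof}[Proof of the Main Theorem]
By $(\ref{density})$ we may take $\Lambda=\max(1,\omega_{m})\Theta(T)$. Let $g\in\Sym(T)$ have linear part $O$ with $\|O-I\|<c/\Theta(T)$. For small $c$ we have $O=e^{A}$, where $A$ is skew-symmetric, $\|A\|\leq2\|O-I\|$, and $\ker A=\ker(O-I)$. After moving the origin, $g(p)=Op+a$ with $Aa=0$. So $g$ is the time-one map of $K(p)=Ap+a$.

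The constant forms which calibrate $T$ make up a nonempty compact convex set. It is invariant under $O$ because $g_{\#}T=T$. Averaging over the closure of the group generated by $O$, we find such a form $\varphi$ with $O^{*}\varphi=\varphi$. The map induced by $A$ on $m$-covectors is skew-symmetric, with eigenvalues of modulus at most $m\|A\|<2\pi$. So it annihilates every $m$-covector fixed by $e^{A}$, and $\varphi$ is invariant under all $e^{tA}$. Now Proposition \ref{entire} with $\kappa=0$ shows that the flow of $K$ preserves $T$, if $c$ is small. When $g$ is a translation we have $A=0$. This proves part 1.

For part 2, write $\mathcal{G}=\Sym(T)$, which is a closed subgroup of the isometry group. Let $\mathcal{L}:\mathcal{G}\to O(N)$ be the linear part and let $S$ be the closure of $\mathcal{L}(\mathcal{G})$. By part 1 there is an open ball $U\subset O(N)$ about the identity, of radius $\delta=c'/\Theta(T)\leq1$, with $\mathcal{L}^{-1}(U)\subset\mathcal{G}^{0}$. So $S\cap U$ is contained in the closure of $\mathcal{L}(\mathcal{G}^{0})$. This closure is therefore an open connected subgroup of $S$, and equals $S^{0}$. By Lemma \ref{count}, $S$ has at most $C\,\Theta(T)^{\lfloor N/2\rfloor}$ components.

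Finally, if $\mathcal{L}(g)\in S^{0}$, then $\mathcal{L}(gh^{-1})\in U$ for some $h\in\mathcal{G}^{0}$, so $g\in\mathcal{G}^{0}$. Thus $\mathcal{G}/\mathcal{G}^{0}$ injects into $S/S^{0}$.
\end{proof}

\section{Construction of Competitors for Periodic Cycles}

From now on $T$ is an area-minimizing $m$-cycle as in Theorem \ref{periodic}. Write $\R^{N}=\R^{n}\times\R$ with coordinates $(x,z)$. After a rotation and a scaling, $T$ is invariant under $z\mapsto z+1$. Put $e=\partial_{z}$, $r=|x|$, $\pi(x,z)=x$ and $\iota_{t}(x)=(x,t)$. Open balls in $\R^{n}$ are denoted by $D_{s}(x)$, and $D_{s}=D_{s}(0)$.

\subsection{Volume and tilt per period}

Write $\xi=\xi_{h}+e\wedge\xi_{v}$, where $\xi_{h}$ and $\xi_{v}$ are multivectors of $\R^{n}$. With $\theta:=|e^{\perp}|$ we have $|\xi_{h}|=\theta$ and $|\xi_{v}|=|\nabla^{T}z|=\sqrt{1-\theta^{2}}$. Let $\mu:=\|T\|\res\{0\leq z<1\}$, and define two measures on $\R^{n}$, the {\it volume} and the {\it tilt} per period, by
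\begin{align*}
\cV:=\pi_{\#}\mu,\qquad\cE:=\pi_{\#}(\theta^{2}\mu).
\end{align*}
Our aim is to prove $\cE=0$. If $h(p,u)\geq0$ is a Borel function which is invariant under $p\mapsto p+e$, then summing over the periods gives
\begin{align}\label{average}
\int_{0}^{1}\int h(p,z(p)-t)\,d\|T\|(p)\,dt=\int\int_{\R}h(p,u)\,du\,d\mu(p).
\end{align}

\begin{lemma}\label{perioddensity}
If $R\geq1$ and $\cV(D_{R})\leq\Lambda R^{m-1}$, then $\cV(D_{s}(x)\cap D_{R/2})\leq8^{m}\Lambda s^{m-1}$ for all $x\in\R^{n}$, $s>0$.
\end{lemma}
\begin{proof}
We may assume that $s<R/8$ and that there is a point $y\in D_{s}(x)\cap D_{R/2}$. For every $t$, the ball $B_{R/2}((y,t))$ has mass at most $(R+1)\cV(D_{R})\leq2\Lambda R^{m}$. By monotonicity, $\|T\|(B_{3s}((y,t)))\leq2\cdot6^{m}\Lambda s^{m}$. This ball contains $D_{2s}(y)\times(t-s,t+s)$. By $(\ref{average})$, the average mass of the latter set over $t\in(0,1)$ is $2s\,\cV(D_{2s}(y))$. Since $D_{s}(x)\subset D_{2s}(y)$, the claim follows.
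\end{proof}

For almost every $t$, the hyperplanes $\{z=t\pm\frac12\}$ carry no mass and $S_{t}:=\pi_{\#}\langle T,z,t+\frac12\rangle$ is an $(m-1)$-cycle in $\R^{n}$. By $(\ref{coarea})$,
\begin{align}\label{slices}
\int_{0}^{1}\|S_{t}\|\,dt=\pi_{\#}\left(\sqrt{1-\theta^{2}}\,\mu\right)\leq\cV-\frac12\cE.
\end{align}
Let $T_{t}:=T\res\{|z-t|<\frac12\}$ be one period of $T$. Let $C_{t}$ be the vertical cylinder over $S_{t}$, that is, the image of $\cur{t-\frac12,t+\frac12}\times S_{t}$ under $(z,x)\mapsto(x,z)$. By periodicity $\partial T_{t}=\partial C_{t}$, so
\begin{align*}
U_{t}:=T_{t}-C_{t}
\end{align*}
is a cycle supported in the slab $\{|z-t|\leq\frac12\}$. As $\pi_{\#}C_{t}=0$, the projection $P:=\pi_{\#}U_{t}=\pi_{\#}T_{t}$ is an $m$-cycle in $\R^{n}$. It is given by $P(\omega)=\int(\omega\circ\pi)(\xi_{h})\,d\mu$. So it does not depend on $t$, and
\begin{align}\label{Pmass}
\|P\|\leq\pi_{\#}(\theta\mu).
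\end{align}

\subsection{Surgery on one period}

We replace $T_{t}$ by $C_{t}$ over a ball. To join the two along the boundary of the ball, we compress $T_{t}$ vertically until it is almost equal to $P$, and then use a filling of $P$.

\begin{proposition}\label{surgery}
Let $s,\ell>0$ with $s+\ell+1\leq R$, and let $\delta\in(0,1)$. Let $W$ be a compactly supported integral $(m+1)$-current in $\R^{n}$ such that $P=\partial W$ on $\{s<r<s+\ell\}$. Then
\begin{align*}
\frac{\ell}{2}\,\cE(D_{s})\leq\left(1+\log\frac1\delta\right)\cE(D_{s+\ell+1}\setminus D_{s})+\delta\,\cV(D_{R})+\M(W).
\end{align*}
\end{proposition}
\begin{proof}
Fix $t$ as above. For $\rho\in(s,s+\ell)$ put
\begin{align*}
w(x):=\min\{1,\ \delta+(|x|-\rho)_{+}\},\qquad F(x,z):=(x,\ t+w(x)(z-t)).
\end{align*}
For almost every $\rho$, the two spheres where $w$ is not smooth have $\cV$-measure zero, and the currents
\begin{align*}
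\Gamma:=\partial(U_{t}\res\{r<\rho\}),\qquad Y:=-\langle W,r,\rho\rangle
\end{align*}
are integral. The support of the cycle $P-\partial W$ misses $\partial D_{\rho}$, so
\begin{align*}
\partial Y=\partial((\partial W)\res D_{\rho})=\partial(P\res D_{\rho})=\pi_{\#}\Gamma.
\end{align*}
Let $Y'$ be the image of $\cur{0,1}\times\Gamma$ under $(\sigma,x,z)\mapsto(x,t+\sigma\delta(z-t))$. Since $w=\delta$ on $\partial D_{\rho}$,
\begin{align*}
\partial Y'=F_{\#}\Gamma-\iota_{t\#}\pi_{\#}\Gamma,\qquad\M(Y')\leq\frac{\delta}{2}\,\M(\Gamma).
\end{align*}
As $\partial(U_{t}\res\{r\geq\rho\})=-\Gamma$, the current
\begin{align*}
U':=F_{\#}(U_{t}\res\{r\geq\rho\})+Y'+\iota_{t\#}Y
\end{align*}
is a cycle. It agrees with $U_{t}$ outside $Q:=\overline{D}_{\rho+1}\times[t-\frac12,t+\frac12]$. Our competitor is $T+U'-U_{t}$, in which $T_{t}=C_{t}+U_{t}$ is replaced by $C_{t}+U'$. The map $F$ sends $C_{t}$ to $C_{t}\res\{|z-t|<w/2\}$, so
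\begin{align*}
C_{t}+U'=C_{t}\res\{r<\rho\}+F_{\#}(T_{t}\res\{r\geq\rho\})+C_{t}\res\{r\geq\rho,\ |z-t|\geq w/2\}+Y'+\iota_{t\#}Y.
\end{align*}
Let $\mathcal{A}:=\overline{D}_{\rho+1}\setminus D_{\rho}$, and let $J$ be the Jacobian of $F$ along $\xi$. Comparing masses in $Q$, we obtain
\begin{align}\label{compare}
\cV(\overline{D}_{\rho+1})\leq\|S_{t}\|(D_{\rho})+\int_{\mathcal{A}\times\R}J\,d\|T_{t}\|+\int_{\mathcal{A}}(1-w)\,d\|S_{t}\|+\frac{\delta}{2}\M(\Gamma)+\M(Y).
\end{align}

We now average over $t$. With $u=z-t$, the map $dF$ sends $\xi$ to $\xi_{h}+e\wedge(w\xi_{v}+u\zeta)$, where $\zeta$ is the contraction of $\xi_{h}$ with $dw$. As $|dw|\leq1$ we have $|\zeta|\leq\theta$, and
\begin{align*}
J^{2}=\theta^{2}+w^{2}(1-\theta^{2})+2uw\langle\xi_{v},\zeta\rangle+u^{2}|\zeta|^{2}.
\end{align*}
The term which is linear in $u$ has mean zero on $(-\frac12,\frac12)$. Using $J\leq\frac12(w+J^{2}/w)$, we get
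\begin{align*}
\int_{-1/2}^{1/2}J\,du\leq w+\frac{13}{24}\frac{\theta^{2}}{w}\leq w+\frac{\theta^{2}}{w}.
\end{align*}
By $(\ref{average})$ and $(\ref{slices})$, the average over $t\in(0,1)$ of the first three terms on the right of $(\ref{compare})$ is therefore at most
\begin{align*}
\cV(D_{\rho})-\frac12\cE(D_{\rho})+\cV(\mathcal{A})+\int_{\mathcal{A}}\frac{d\cE}{w}.
\end{align*}
For the last two terms, $(\ref{coarea})$ gives
\begin{align*}
\int_{s}^{s+\ell}\M(\Gamma)\,d\rho\leq\cV(D_{R})+\|S_{t}\|(D_{R}),\qquad\int_{s}^{s+\ell}\M(Y)\,d\rho\leq\M(W).
\end{align*}
Integrating $(\ref{compare})$ over $\rho\in(s,s+\ell)$ and $t\in(0,1)$, we arrive at
\begin{align*}
\frac{\ell}{2}\,\cE(D_{s})\leq\int_{s}^{s+\ell}\int_{\mathcal{A}}\frac{d\cE}{w}\,d\rho+\delta\,\cV(D_{R})+\M(W).
\end{align*}
In the double integral only points of $D_{s+\ell+1}\setminus D_{s}$ contribute. For each of them the integral in $\rho$ is at most $\int_{0}^{1}\min\{1,\delta+v\}^{-1}dv=\delta+\log(1/\delta)$.
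\end{proof}

\section{Decay of the Tilt}

\subsection{Hole filling}

We combine Propositions \ref{quadratic} and \ref{surgery} with Widman's hole-filling argument \cite{Widman}. Let $C_{2}:=8^{m}C_{1}$, where $C_{1}$ is the constant of Proposition \ref{quadratic} for $d=n$.

\begin{proposition}\label{decay}
Suppose that $R,\Lambda\geq1$ and $\cV(D_{R})\leq\Lambda R^{m-1}$, and put $\ell:=C_{2}\Lambda$. Then
\begin{align*}
\cE(D_{R/4})\leq\left(\frac67\right)^{\lfloor R/(20\ell)\rfloor}\cE(D_{R/2})+4e^{-\ell}\,\cV(D_{R}).
\end{align*}
\end{proposition}
\begin{proof}
Put $\delta:=e^{-\ell}$. Let $s>0$ with $s+5\ell\leq R/2$, and write $\Delta:=\cE(D_{s+5\ell})-\cE(D_{s})$. Choose $s_{1}\in(s,s+\ell)$ and $s_{2}\in(s+4\ell,s+5\ell)$ such that the restriction $Z$ of $P$ to $\Omega:=D_{s_{2}}\setminus D_{s_{1}}$ is integral. Then $\partial Z$ is supported in $\partial\Omega$.

By $(\ref{Pmass})$ and Lemma \ref{perioddensity}, Proposition \ref{quadratic} applies to $Z$ with $k=m$, $\lambda=\mu\res\pi^{-1}(\Omega)$, $H=\pi$, $b=1$ and the density constant $8^{m}\Lambda$. It gives $W$ with
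\begin{align*}
P=\partial W\quad\mbox{on $\{s+2\ell<r<s+3\ell\}$},\qquad\M(W)\leq\delta\,\cV(D_{R})+\ell\Delta.
\end{align*}
Since $\ell\geq1$, Proposition \ref{surgery} with $s+2\ell$ in place of $s$ yields
\begin{align*}
\frac{\ell}{2}\,\cE(D_{s})\leq(1+\ell)\Delta+2\delta\,\cV(D_{R})+\ell\Delta.
\end{align*}
Hence $\cE(D_{s})\leq6\Delta+4\delta\,\cV(D_{R})$, that is,
\begin{align*}
\cE(D_{s})\leq\frac67\,\cE(D_{s+5\ell})+\frac47\,\delta\,\cV(D_{R}).
\end{align*}
Starting from $s=R/4$, we can iterate this inequality $\lfloor R/(20\ell)\rfloor$ times.
\end{proof}

\subsection{Splitting of periodic area-minimizing cycles}

\begin{proof}[Proof of Theorem \ref{periodic}]
Put $\alpha:=2^{m+2}\varepsilon_{0}$. The ball $B_{2R}$ contains $D_{R}\times[0,\lfloor R\rfloor)$, so the hypothesis gives $\cV(D_{R})\leq\alpha R^{m}$ for all large $R$. Choose $\varepsilon_{0}$ so small that
\begin{align*}
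\left(\frac67\right)^{\lfloor1/(20C_{2}\alpha)\rfloor}\leq2^{-m-1}.
\end{align*}
For all large $R$, Proposition \ref{decay} with $\Lambda=\alpha R$ gives
\begin{align*}
\cE(D_{R/4})\leq2^{-m-1}\cE(D_{R/2})+4\alpha R^{m}e^{-C_{2}\alpha R}.
\end{align*}
Suppose that $\cE\neq0$. The last term tends to zero, so it is at most $\frac14\cE(D_{R/4})$ for large $R$. Then $\cE(D_{R/2})\geq\frac32\cdot2^{m}\,\cE(D_{R/4})$ for all large $R$. This contradicts $\cE(D_{R})\leq\cV(D_{R})\leq\alpha R^{m}$.

Hence $e\wedge\xi=0$ almost everywhere. As in the proof of Lemma \ref{sweep}, the homotopy formula shows that $T$ is invariant under all translations in the direction $e$.
\end{proof}

\end{document}
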